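# Optimal Output Exponents for Enumerating Minimal Hitting Sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the cost of listing the minimal hitting sets of a hypergraph depends on their number $M$. For input size $s$ and $N=s+M$, we give an algorithm with running time $N^{O(1+\sqrt{\log s/\log\log N})}$. The best previous general bound has $\log N$ in place of $\log s$, and $N$ can be exponential in $s$. A second algorithm uses space polynomial in the input alone. On $n$ vertices its exponent is $O(1+\log n/\log\log N)$, up to a factor quasipolynomial in $s$ in the running time. Under Weak ETH, neither the power of $\log s$ nor the power of $\log n$ can be lowered. For every fixed rank $r\ge3$, the optimal exponent of $M$ is exactly $r-1$ under CNF-SETH. This rules out polynomial delay for rank three, the last open rank. The results carry over to the discovery of keys and functional dependencies in databases.

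## 1. Introduction

Let $H$ be a hypergraph on $V=[n]$ with $m$ edges, none of them empty. A *transversal*, or hitting set, is a vertex set that meets every edge. We write $\mathrm{Tr}(H)$ for the family of inclusion-minimal transversals, and put
$$s=m+n,\qquad M=|\mathrm{Tr}(H)|,\qquad N=s+M.$$
The *rank* of $H$ is its largest edge size. Logarithms are binary, and all algorithms are deterministic.

Bläsius, Friedrich and Schirneck [1] showed that discovering the minimal keys of a table, or its minimal functional dependencies with a given right-hand side, is the same problem as enumerating $\mathrm{Tr}(H)$. They single out two issues: the dependence of the running time on the output, and the memory needed to store that output. We address both.

### Previous results

Fredman and Khachiyan [2] achieved time $N^{O(\log N/\log\log N)}$. Elbassioni, Gajjala and Ray [3] recently improved this to $N^{O(\sqrt{\log N/\log\log N})}$. Used for enumeration, their algorithm stores all solutions found so far. Kobayashi, Kurita and Wasa [4] gave a reduction from 3-SAT that matches this bound as a function of $N$ alone.

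In enumeration, however, the output may be far larger than the input. The exponent in [3] can then be polynomial in $n$. Bounds for such unbalanced instances are given in [5, 6], and algorithms using space polynomial in the input in [5, 7]. To our knowledge, the best general exponent known when $\log M=(\log s)^c$, for fixed $c\ge2$, was $(\log s)^{1-o(1)}$, even with unlimited space.

For fixed rank $r$, output-polynomial algorithms are classical [8, 9], and rank two admits polynomial delay [10]. Mary [11] showed that under SETH the exponent of $M$ is at least $\lfloor r/2\rfloor$. This excludes polynomial delay for $r\ge4$. He left rank three open.

A refutation of ETH, and hence of SETH, has been announced [12]. We therefore use two hypotheses that are not known to be ruled out by it [13].

- **Weak ETH.** For no $\delta>0$ can 3-SAT on $\nu$ variables be solved in time $2^{O(\nu^{1-\delta})}$.
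- **CNF-SETH** (called Weak SETH in [13]). For no $\delta>0$ can satisfiability of CNF formulas $\varphi$ of unrestricted width be decided in time $2^{(1-\delta)\nu}|\varphi|^{O(1)}$.

### New results

**Theorem 1.** Given $H$ and $F\subseteq\mathrm{Tr}(H)$, one can find a member of $\mathrm{Tr}(H)\setminus F$, or determine that there is none, in time
$$N^{O\left(1+\sqrt{\log s/\log\log N}\right)},\qquad\text{where } N=s+|F|.$$
Hence $\mathrm{Tr}(H)$ can be enumerated within the same bound with $N=s+M$.

This contains the time bound of [3], and improves it whenever $M$ is superpolynomial in $s$.

**Theorem 2.** Let $\tilde N=M+2^{(\log s)^4}$. The following can be done without repetitions in space $s^{O(1)}$.

(a) Given $t\ge1$, list all minimal transversals of size at most $t$ in time $\tilde N^{O(1+\log t/\log\log\tilde N)}$. For $t=n$ this lists all of $\mathrm{Tr}(H)$.

(b) If $H$ has rank $r$, list $\mathrm{Tr}(H)$ in time
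$$\tilde N^{O\left(1+\sqrt{\log s/\log\log\tilde N}\,+\,\log r/\log\log\tilde N\right)}.$$

So for rank up to $2^{\sqrt{\log s}}$, the bound of Theorem 1 holds in polynomial space, up to a factor quasipolynomial in the input.

**Theorem 3.** Assume Weak ETH. For all constants $C$ and $\varepsilon>0$, no algorithm enumerates $\mathrm{Tr}(H)$ in time
$$2^{(\log s)^C}N^{(\log s)^{1/2-\varepsilon}}\qquad\text{or}\qquad 2^{(\log s)^C}N^{(\log n)^{1-\varepsilon}},$$
even with unlimited space and for rank $O(\log s)$.

**Theorem 4.** Fix $r\ge3$. For rank at most $r$, $\mathrm{Tr}(H)$ can be enumerated in time $s^{O(r)}M^{r-1}$ and polynomial space. Under CNF-SETH, it cannot be enumerated in time $s^{O(1)}M^{r-1-\varepsilon}$ for any $\varepsilon>0$. In particular, rank three then admits no polynomial-delay algorithm.

The upper bound in Theorem 4 is a form of the classical recursion [9, 14]. The matching lower bound is new.

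**Databases.** For a table with $n$ columns and $\rho$ rows, the minimal keys are the minimal transversals of a hypergraph with $n$ vertices and at most $\rho^2$ edges. The minimal functional dependencies come from $n$ such hypergraphs. Conversely, the minimal transversals of any $H$ are the minimal keys of a table with $n$ columns and at most $m+1$ rows [1, Section 3]. Theorems 1 and 2 therefore give discovery algorithms for both kinds of dependency, and the lower bounds apply to key discovery. In particular, discovery in polynomial space is possible with an exponent logarithmic in the number of columns, up to a factor quasipolynomial in the table size.

**What remains open.** We do not obtain the bound of Theorem 1 in polynomial space for all hypergraphs. The remaining case has both very large edges and very large minimal transversals.

## 2. Proof of Theorem 1

A *gap* is a transversal of $H$ that contains no member of $F$. A gap exists if and only if $F\ne\mathrm{Tr}(H)$, and shrinking a gap gives a new minimal transversal. We may assume that $N$ exceeds a large constant. Put
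$$L=\lceil\log 3s\rceil,\quad K=\lceil\log 3N\rceil,\quad \lambda=\lceil\log K\rceil,\quad d=\lceil\sqrt{L/\lambda}\,\rceil,\quad g=\lceil dK/L\rceil .$$
Then $d\le g\le K$ and $d^2\lambda\ge L$. A vertex or an edge can be named with $L$ bits, and a member of $F$ with $K$ bits.

We show that if a gap exists, a fixed polynomial-time decoder produces some gap from a string of $O(dK)$ bits. Trying all strings and testing the results proves the first statement of the theorem. Repeating this $M+1$ times proves the second.

Forced choices, completions, grouping, and the use of many surprises of one kind to start a new phase come from [3]. We add separate budgets for the two hypergraphs and the switching argument of Stages 1 and 2.

### 2.1 Forced positions and completions

We build a gap $X$ by deciding the positions $1,\dots,n$ in order. At each position, a rule given in Section 2.3 *prefers* "in" or "out", depending on the earlier decisions. We follow the preference if the decisions then still extend to a gap. Otherwise we take the other value and call the position *forced*.

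If $v\in X$ is forced, then $X\setminus\{v\}$ is not a gap. So there is an edge $E_v$ with $E_v\cap X=\{v\}$. If $u\notin X$ is forced, then $X\cup\{u\}$ is not a gap. So there is $T_u\in F$ with $T_u\setminus X=\{u\}$. Since $T_u$ meets $E_v$,
$$u\in E_v\quad\text{or}\quad v\in T_u. \tag{1}$$

A *completion at $p$* is a set of one of the forms
$$(X\cap[p])\cup\Big(\{p+1,\dots,n\}\setminus\bigcup\mathcal A\Big),\qquad (X\cap[p])\cup\Big(\{p+1,\dots,n\}\cap\bigcup\mathcal B\Big),$$
where $\mathcal A\subseteq H$ with $|\mathcal A|\le g$, and $\mathcal B\subseteq F$ with $|\mathcal B|\le d$. Given $X\cap[p]$, a completion is described by $O(dK)$ bits.

Let $p^*$ be least such that some completion at $p^*$ is a gap. It exists because $X$ is a completion at $n$. If $p^*=0$ we are done. Otherwise fix $p=p^*-1$. It suffices to describe $X\cap[p]$ with $O(dK)$ bits.

**Lemma 5.**

(a) Any set $S$ of at most $g$ forced positions in $X\cap[p]$ lies in some $T\in F$ with $T\cap[p]\subseteq X$.

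(b) Any set $S$ of at most $d$ forced positions in $[p]\setminus X$ lies in some $E\in H$ with $E\cap[p]\cap X=\emptyset$.

Both statements include $S=\emptyset$.

*Proof.* (a) The completion at $p$ with $\mathcal A=\{E_v:v\in S\}$ contains $X$, so it is a transversal. It is not a gap, so it contains some $T\in F$. For $v\in S$, the completion meets $E_v$ only in $v$. As $T$ meets $E_v$, we get $v\in T$.

(b) The completion at $p$ with $\mathcal B=\{T_u:u\in S\}$ is contained in $X$, so it contains no member of $F$. It is not a gap, so it misses some edge $E$. For $u\in S$, the completion contains $T_u\setminus\{u\}$. As $T_u$ meets $E$, we get $u\in E$. ∎

### 2.2 Predictors

A *$\mu$-predictor* runs over an interval of positions. It starts with weight 1 on every member of $F$ and of $H$. At position $x$ it acts as follows.

- If the members of $F$ containing $x$ carry at most $\mu^{-2}$ times the total weight of $F$, it predicts "out".
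- Otherwise, if the edges containing $x$ carry at most $\mu^{-2}$ times the total weight of $H$, it predicts "in".
- Otherwise it makes no prediction, and $x$ is *open*.

An *in-surprise* is a position in $X$ that was predicted "out". An *out-surprise* is a position outside $X$ that was predicted "in". Once $x$ is decided, the weights are updated.

- If $x\in X$, the edges containing $x$ get weight 0. If $x\notin X$, the members of $F$ containing $x$ get weight 0.
- At an in-surprise, the weights of the members of $F$ containing $x$ are multiplied by $\mu$. At an out-surprise, the weights of the edges containing $x$ are multiplied by $\mu$.

**Lemma 6.** Suppose a $\mu$-predictor has run over an interval $J\subseteq[p]$, with at most $\mu$ surprises of each kind.

(a) Each $T\in F$ with $T\cap J\subseteq X$ contains at most $K/\log\mu$ in-surprises. Each $E\in H$ with $E\cap J\cap X=\emptyset$ contains at most $L/\log\mu$ out-surprises.

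(b) At most $2K\mu^2$ positions of $J$ are open.

*Proof.* Only in-surprises increase the total weight of $F$, each by a factor of at most $1+1/\mu$. So this weight stays below $3|F|\le2^K$. A set $T$ as in (a) that contains $j$ in-surprises has weight $\mu^j$. This gives the first claim, and the second follows in the same way from $3m\le 2^L$.

Each open position outside $X$ multiplies the weight of $F$ by at most $1-\mu^{-2}$. By Lemma 5 with $S=\emptyset$, the final weight is at least 1. So there are at most $K\mu^2$ such positions. Symmetrically, at most $L\mu^2$ open positions lie in $X$. ∎

Put $\mu_*=4^{d\lambda}$, so that $\mu_*\ge K\ge g$.

**Lemma 7.** On an interval in $[p]$, a $\mu_*$-predictor has fewer than $g$ in-surprises and fewer than $d$ out-surprises, provided its predictions are used as preferences.

*Proof.* Suppose not, and stop as soon as one of the two counts is reached. Surprises are forced, so Lemmas 5 and 6(a) give
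$$g\le \frac{K}{2d\lambda}\le\frac{dK}{2L}\qquad\text{or}\qquad d\le\frac{L}{2d\lambda}\le\frac d2 .$$
Both are false. ∎

### 2.3 The preference rule

There are two parameter settings.

- *Unbalanced case*, $K\ge L^{9/8}$: put $\mu=\mu_*$ and $q=\lceil K^{1/10}\rceil$.
- *Balanced case*, $K<L^{9/8}$: put $\mu=4^d$ and $q=2$.

Let $\Delta=2K\mu^2$ and $h=\lceil q\ln\Delta\rceil+1$. In both cases
$$hL=O(dK),\qquad \log\Delta/\log q=O(d). \tag{2}$$
Indeed, in the unbalanced case $\log\Delta=O(d\lambda)$, $\log q=\Omega(\lambda)$ and $L\le K^{8/9}$. In the balanced case $\lambda=O(\log L)=O(d)$, so $\log\Delta=O(d)$.

At a position that is not open, we always prefer the predicted value. At open positions the preference depends on the stage. Stages 1 and 2 share one $\mu$-predictor.

**Stage 1.** Prefer "in" at open positions. Let $Q$ be the set of open positions decided so far in this stage. The stage ends as soon as $Q\setminus X$ is not the intersection of $Q$ with a union of at most $h$ edges.

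**Stage 2.** Prefer "out" at open positions.

**Stage 3.** This stage occurs only in the balanced case. It starts, cutting short Stage 1 or 2, as soon as there is a set $S$ of $d^2$ surprises of one kind. It uses a fresh $\mu_*$-predictor. At open positions, prefer "in" if $S$ consists of in-surprises, and "out" otherwise.

The rule depends only on earlier decisions, so $X$ and $p$ are well defined. Within $[p]$, every predictor satisfies the hypothesis of Lemma 6, by Lemma 7 or because $d^2\le4^d$.

### 2.4 Describing $X\cap[p]$

From now on we consider only positions in $[p]$. The decoder receives $p$, the stage boundaries, and the kind of Stage 3. It simulates the predictors while it recovers the decisions from left to right. So at each position it knows the prediction, or knows that the position is open.

We use the greedy covering bound: if every element of a set $U$ lies in at least a fraction $\alpha$ of the members of an indexed family, then some $j$ members leave at most $(1-\alpha)^j|U|$ elements uncovered.

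**Positions that are not open.** For a $\mu_*$-predictor we list the surprises. By Lemma 7 this costs $O((g+d)L)=O(dK)$ bits.

The $4^d$-predictor has at most $d^2$ surprises of each kind. Split each kind into at most $d$ groups of size at most $d$, and apply Lemma 5 to each group. We get at most $d$ members of $F$ that cover the in-surprises and contain no position of $[p]\setminus X$. We also get at most $d$ edges that cover the out-surprises and contain no position of $[p]\cap X$. These sets determine exactly which predictions are wrong, and they cost $O(dK)$ bits.

**Open positions of Stage 1.** By the stopping rule, at most $h$ edges determine all of these except the last, which takes one more bit. By (2), the cost is $O(dK)$.

**Open positions of Stage 2.** Suppose there are any. Then Stage 1 ended by its own rule. Let $Q$ be its final set of open positions and $U=Q\setminus X$. Let $I$ be the set of open positions of Stage 2 that lie in $X$. All positions in $U\cup I$ are forced, and $|U|,|I|\le\Delta$.

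We claim that for every nonempty $I'\subseteq I$, some $u\in U$ lies in $E_v$ for fewer than $|I'|/q$ of the $v\in I'$. Otherwise at most $h$ of these edges would cover $U$, because $(1-1/q)^h\Delta<1$. Each of them satisfies $E_v\cap Q\subseteq U$, since $E_v\cap X=\{v\}$ and $v\notin Q$. So $U$ would be the intersection of $Q$ with a union of at most $h$ edges. This contradicts the end of Stage 1.

For such a $u$, (1) shows that $T_u$ misses fewer than $|I'|/q$ elements of $I'$. Apply the claim repeatedly to the uncovered part of $I$. By (2), $O(d)$ sets $T_u$ with $u\in U$ cover $I$. They contain no position of Stage 2 outside $X$. So they determine all open positions of this stage, at cost $O(dK)$.

**Open positions of Stage 3.** By Lemma 6(b) there are at most $2K\mu_*^2=K^{O(d)}$ of these.

Suppose $S$ consists of in-surprises. Every open position $u\notin X$ of Stage 3 is then forced. The set $T_u$ contains no position of Stages 1 and 2 outside $X$. By Lemma 6(a), it contains at most $K/(2d)$ of the $d^2$ elements of $S$. The fraction is at most
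$$\frac{K}{2d^3}\le\lambda^{3/2}L^{-3/8}\le K^{-1/4},$$
since $K<L^{9/8}$ and $N$ is large. By (1), $u$ lies in $E_v$ for at least a fraction $1-K^{-1/4}$ of the $v\in S$. So $O(d)$ of these edges cover all open positions of Stage 3 outside $X$. They contain no position of Stage 3 inside $X$, so they determine all its open positions.

Suppose instead that $S$ consists of out-surprises. Every open position $v\in X$ of Stage 3 is then forced, and $E_v$ contains at most $L/(2d)$ elements of $S$. By (1), $v$ lies in $T_u$ for at least a fraction $1-K^{-1/4}$ of the $u\in S$. So $O(d)$ of the sets $T_u$ determine the open positions in the same way.

The whole description has $O(dK)$ bits. The weights are integers of polynomial length, so decoding takes polynomial time. This proves Theorem 1. ∎

## 3. Polynomial space

For a hypergraph $G$ and a vertex set $Z$, let $G/Z=\{E\in G:E\cap Z=\emptyset\}$. If $A\in\mathrm{Tr}(G/Z)$, then $A\cup Z$ contains some $T\in\mathrm{Tr}(G)$, and minimality of $A$ gives $A=T\setminus Z$. Hence
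$$|\mathrm{Tr}(G/Z)|\le|\mathrm{Tr}(G)|. \tag{3}$$
Every $v\in A\in\mathrm{Tr}(G)$ has a *private edge*, that is, an edge meeting $A$ only in $v$. We keep $L=\lceil\log3s\rceil$.

### 3.1 Sweeps

The following is a version of the sequential method [9, 14] that adds blocks of vertices.

A *schedule* for $G$ is a sequence $Z_1,\dots,Z_\ell$ of disjoint nonempty vertex sets whose union is a transversal. Put $G_i=G/(Z_1\cup\dots\cup Z_i)$, so that $G_0=G$ and $G_\ell=\emptyset$. For a transversal $A$ of $G_i$, let $\pi_i(A)\in\mathrm{Tr}(G_i)$ be obtained by scanning $A$ in increasing order and deleting each vertex that can be deleted.

For $A\in\mathrm{Tr}(G)$ define
$$A_0=A,\qquad A_i=\pi_i(A_{i-1}),\qquad D_i=A_{i-1}\setminus A_i .$$
We call the $D_i$ the *pieces* of $A$. The set $D_i$ meets every edge of $G_{i-1}/A_i$. The private edges of its vertices with respect to $A_{i-1}$ belong to that hypergraph. Therefore
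$$D_i\in\mathrm{Tr}(G_{i-1}/A_i). \tag{4}$$

A *lister* is a procedure that takes a hypergraph and prints vertex sets. It may print repetitions and sets that are not minimal transversals.

**Lemma 8.** Let $|\mathrm{Tr}(G)|\le M$. Given a schedule and listers $P_1,\dots,P_\ell$, there is a procedure, the *sweep*, that prints distinct members of $\mathrm{Tr}(G)$. It prints every $A$ such that $P_i(G_{i-1}/A_i)$ prints $D_i$ for all $i$. Its time is at most $Ms^{O(1)}$ times that of the slowest lister call. Its space is that of one call plus $s^{O(1)}$.

*Proof.* Consider the tree with root $(\ell,\emptyset)$ whose nodes are pairs $(i,B)$ with $B\in\mathrm{Tr}(G_i)$. The children of $(i,B)$ are the pairs $(i-1,B\cup D)$ such that

- $P_i(G_{i-1}/B)$ prints $D$,
- $B\cup D\in\mathrm{Tr}(G_{i-1})$, and
- $\pi_i(B\cup D)=B$.

The last condition gives each node at most one parent. By (3) there are at most $(n+1)M$ nodes.

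Traverse the tree depth first and print the nodes with $i=0$. To find the next child of a node, rerun its lister to the end and keep the lexicographically least valid child after the previous one. No call is ever suspended, and there are at most twice as many calls as nodes. If $A$ satisfies the stated condition, the pairs $(i,A_i)$ form a path from the root to $(0,A)$. ∎

### 3.2 Schedules with small pieces

The main step is a small family of schedules, one of which cuts any given solution into small pieces.

**Lemma 9.** Let $G$ have at most $m$ edges, all nonempty, and let $q\ge2$ be an integer. There is a decoder, running in time polynomial in $s$ and $q$, that maps each string of $O(qL^3)$ bits to a schedule for $G$ or rejects it. For every $t\ge q$ and every $A\in\mathrm{Tr}(G)$ with $|A|\le t$, some string gives a schedule in which all pieces of $A$ have size at most $t/q$.

*Proof.* We build the schedule in rounds. The decoder keeps the current hypergraph $G_i$ and a set $W$ of available vertices, initially $V$. A round either discards vertices from $W$, or appends a set $Z\subseteq W$ to the schedule and removes it from $W$. We maintain $A_i\subseteq W$, so every edge of $G_i$ meets $W$. We stop when $G_i$ is empty.

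Let $z\ge1$ be the least power of two with $|E\cap W|\le z$ for all $E\in G_i$. Call an edge of $G_i$ *large* if $|E\cap W|>z/2$, and let $b\ge1$ be the number of large edges. For $x\in W$, let $\deg(x)$ be the number of large edges containing $x$. Put
$$\Phi=\sum_{x\in W}\deg(x),\qquad\text{so that}\quad zb/2<\Phi\le zb .$$
The decoder knows all these quantities.

For the analysis, choose a private edge $E_v\in G_i$ for each $v\in A_i$. The *load* of $x\in W$ is the number of $v$ with $x\in E_v$. The total load is at most $zt$. Call $x$ *heavy* if its load exceeds $t/q$. Vertices of $A_i$ have load 1, so they are not heavy.

If we append $Z$, every $v$ with $E_v\cap Z=\emptyset$ stays in $A_{i+1}$. So the size of the new piece is at most the total load of $Z$. Also $A_{i+1}\cap Z=\emptyset$, which preserves the invariant. Put $\delta=1/(32q)$.

*Case 1: the heavy vertices have total degree at least $\Phi/2$.* Each heavy vertex lies in more than $t/q$ of the at most $t$ edges $E_v$. By averaging, the heavy vertices of some $E_v$ have total degree at least $\Phi/(2q)$. Discard $E_v\setminus\{v\}$ from $W$. This removes those vertices and no vertex of $A_i$. The round is specified by $(E_v,v)$.

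*Case 2: some vertex $x$ that is not heavy has $\deg(x)\ge\delta b$.* Append $\{x\}$. The round is specified by $x$.

*Case 3: neither of the above holds.* Then $W'=\{x\in W:\deg(x)<\delta b\}$ contains all vertices of $W$ that are not heavy. So its total degree exceeds $\Phi/2>zb/4$.

The decoder builds $zq$ disjoint subsets of $W'$, one after another. To the current set it repeatedly adds the first unused vertex of $W'$ for which more than half of the large edges containing it are not yet met by that set. It closes the set once the set meets at least $\delta b$ large edges.

We check that a suitable vertex always exists. Each set, closed or not, meets fewer than $2\delta b$ large edges, and so has total degree less than $4\delta b$. The used vertices therefore have total degree at most $4\delta b\cdot zq=zb/8$. The unused vertices of $W'$ have total degree more than $zb/8$. At most $\delta bz\le zb/32$ of their incidences are with large edges already met by the current, unclosed set. This is less than half, so some unused vertex is suitable.

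The $zq$ sets are disjoint, so one of them has total load at most $t/q$. Append it. The round is specified by its index, which is at most $n$.

In all cases the round is specified by $O(L)$ bits, and any new piece has size at most $t/q$. In Cases 2 and 3, at least $\delta b$ large edges disappear, and they contribute at least $\delta bz/2\ge\Phi/(64q)$ to $\Phi$. While $z$ stays fixed no edge becomes large, so every round multiplies $\Phi$ by at most $1-1/(64q)$. Since $1\le\Phi\le mn$, each value of $z$ lasts $O(qL)$ rounds. The value $z$ never increases and takes $O(L)$ values. Hence there are $O(qL^2)$ rounds. ∎

### 3.3 Proof of Theorem 2

**Small solutions.** We define a lister $\mathrm{Small}(G,t)$. If $t\le q$, it prints all sets of size at most $t$. Otherwise it runs through all schedules given by Lemma 9. For each one it performs the sweep with every $P_i$ equal to $\mathrm{Small}(\cdot,t/q)$.

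By (4), Lemmas 8 and 9, and induction, it prints every minimal transversal of $G$ of size at most $t$. All hypergraphs that occur have the form $H/Z$, so (3) applies to them. The running time is
$$\big(M\,2^{qL^3}\big)^{O(1+\log t/\log q)}. \tag{5}$$

**Small edges.** Fix $\mu\ge2$. We define a lister $\mathrm{Rank}(G)$ for hypergraphs of rank at most $r$. If $G$ has no edge, it prints $\emptyset$. Otherwise let $b=|G|$ and build a schedule as follows.

1. While the current $G_i$ has a vertex $x$ that lies in at least one and at most $b/\mu$ edges, append $\{x\}$. Use $\mathrm{Rank}$ as the lister for this step.
2. If edges remain, each of their vertices lies in more than $b/\mu$ of them. So there are at most $r\mu$ such vertices. Append them as one set, with lister $\mathrm{Small}(\cdot,r\mu)$.

Then perform the sweep. In a step of the first kind, a lister call receives $G_{i-1}/B$ with $B\in\mathrm{Tr}(G_i)$. All its edges contain $x$, so there are at most $b/\mu$ of them. By (4) and induction, $\mathrm{Rank}(G)$ prints all of $\mathrm{Tr}(G)$. Its running time is
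$$(Ms)^{O(1+L/\log\mu)}\cdot\big(M\,2^{qL^3}\big)^{O(1+\log(r\mu)/\log q)}. \tag{6}$$

**Parameters.** Let $K=\lceil\log M\rceil+L^4=\Theta(\log\tilde N)$ and $\lambda=\lceil\log K\rceil$. Choose
$$q=\lceil K^{1/4}\rceil,\qquad \log\mu=\lambda\,\lceil\sqrt{L/\lambda}\,\rceil .$$
Then $qL^3=O(K)$ and $\log q=\Theta(\lambda)$. So (5) and (6) become the bounds in (a) and (b).

The value $M$ is not known, but the listers are correct for every choice of parameters. There are only $n+1$ candidates for $K$. Run the corresponding listers in parallel without output, and select the first that finishes.

Finally, rerun the selected lister at most $M+1$ times. In each run, find and output the lexicographically next minimal transversal, of size at most $t$ in case (a). The recursion depth and the data stored at each level are polynomial in $s$. This proves Theorem 2. ∎

### 3.4 The upper bound in Theorem 4

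A hypergraph of rank at most one has at most one minimal transversal, which is found in polynomial time.

For rank $r$, sweep with the schedule $\{1\},\dots,\{n\}$. Every edge of a hypergraph $G'$ passed to $P_i$ contains $i$. So each minimal transversal of $G'$ is either $\{i\}$ or a minimal transversal of
$$G''=\{E\setminus\{i\}:E\in G'\}.$$
Here $G''$ has rank at most $r-1$, and $\mathrm{Tr}(G'')\subseteq\mathrm{Tr}(G')$ has at most $M$ members. Let $P_i$ print $\{i\}$ and then recurse on $G''$, unless $G''$ has an empty edge. By Lemma 8, each of the $r-1$ levels costs a factor $Ms^{O(1)}$ in time and adds polynomial space. ∎

## 4. Lower bounds

We label partial assignments by polynomials, as in [4], and enumerate from the side with small edges, as in [11]. The new point is that each block of variables may use its own evaluation point. This lowers the rank from $2t$ to $t+1$ while keeping the number of spurious solutions small.

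**Lemma 10.** Let $\varphi$ be a CNF formula with $\nu$ variables and $c$ clauses. Let $t\ge2$ be an integer and $q\ge\nu+c$ a prime. Put
$$\beta=\lfloor t\log q\rfloor,\qquad k=\lceil\nu/\beta\rceil,\qquad B=((\nu+c)q)^k .$$
In time $(kq^t)^{O(t)}|\varphi|^{O(1)}$ one can construct a hypergraph $H$ of rank at most $t+1$ on at most $kq^t$ vertices. Its minimal transversals consist of one recognizable set for each satisfying assignment of $\varphi$, and at most $B$ others.

*Proof.* Split the variables into $k$ blocks, all but the last of size $\beta$. Let $W_i$ be the set of assignments to block $i$. The vertex set is the disjoint union of the $W_i$. Label each $W_i$ injectively by polynomials over $\mathbb F_q$ of degree less than $t$.

Let $A_1,\dots,A_{k+c}$ be the sets $W_1,\dots,W_k$ together with, for each clause, the set of vertices that satisfy it. Identify the indices $j\in[k+c]$ with distinct field elements. Write $w(j)$ for the value of the label of $w$ at $j$.

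Call a vertex set $Z$ *admissible* if, for every $i$ with $|Z\cap W_i|\ge2$, there is an index $j$ such that
$$Z\cap A_j=\emptyset\quad\text{and}\quad w(j)\text{ is the same for all } w\in Z\cap W_i. \tag{7}$$
Subsets of admissible sets are admissible. Let $H$ consist of the minimal inadmissible sets. Its minimal transversals are then the complements of the maximal admissible sets.

*Rank.* Suppose $Z$ violates the condition at block $i$. Pick distinct $u,v\in Z\cap W_i$. Their labels agree at no more than $t-1$ indices $j$. For each such $j$, the failure of (7) gives a vertex $w_j\in Z$ that either lies in $A_j$, or lies in $W_i$ and has $w_j(j)\ne u(j)$. The set formed by $u$, $v$ and the $w_j$ is already inadmissible, and it has at most $t+1$ elements. So $H$ has rank at most $t+1$, and it can be built by testing all sets of at most that size.

*Satisfying assignments.* An admissible set that meets every $A_j$ has exactly one vertex in each block, so it is a satisfying assignment. Conversely, a satisfying assignment is admissible, and adding any vertex makes it inadmissible.

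*Other maximal sets.* Let $Z$ be maximal admissible and disjoint from some $A_j$. For every block $i$ there is an index $j_i$ satisfying (7). If $|Z\cap W_i|\le1$, any index $j$ with $Z\cap A_j=\emptyset$ will do. Choose $a_i\in\mathbb F_q$ with $w(j_i)=a_i$ for all $w\in Z\cap W_i$. The set
$$\bigcup_{i=1}^k\{w\in W_i:w(j_i)=a_i\}\ \setminus\ \bigcup_{i=1}^kA_{j_i}$$
is admissible and contains $Z$, so it equals $Z$. Thus $Z$ is determined by the $k$ pairs $(j_i,a_i)$, and there are at most $B$ such sets. ∎

An enumeration algorithm now decides $\varphi$. Run it on $H$ for the time it would need if $M\le B$. If it does not stop, then $M>B$ and $\varphi$ is satisfiable. If it stops, inspect its output.

**Proof of the lower bound in Theorem 4.** Put $t=r-1$. Suppose enumeration takes time $s^{O(1)}M^{t-\varepsilon}$, where we may assume $0<\varepsilon\le1$ and $\nu+c\ge2$. For a large integer constant $a$, choose a prime $q$ between $(\nu+c)^a$ and $2(\nu+c)^a$. Then $H$ has size $|\varphi|^{O(1)}$. Since $\log q\ge a$,
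$$\log B\le\Big(1+\frac1a\Big)k\log q\le\frac{1+1/a}{t-1/a}\,\nu+O(\log q).$$
For large $a$ we have $(t-\varepsilon)(1+1/a)/(t-1/a)<1$. So $\varphi$ is decided in time $2^{(1-\delta)\nu}|\varphi|^{O(1)}$ for a constant $\delta>0$, contradicting CNF-SETH. Polynomial delay would give total time $s^{O(1)}M$, which is excluded already for $r=3$. ∎

**Proof of Theorem 3.** We may assume $C\ge1$ and $\varepsilon<1/2$. Let $\varphi$ be a 3-CNF formula, so that $c=O(\nu^3)$ after removing repeated clauses. Take $t=\lceil\nu^{1/(4C)}\rceil$ and a prime $q$ between $\nu+c$ and $2(\nu+c)$. Lemma 10 gives
$$\log n=O(t\log\nu),\qquad \log s=O(t^2\log\nu),\qquad \log(s+B)=O(\nu/t).$$
For large $\nu$ the first block has at least $2^t$ assignments, so the rank is $O(\log s)$.

The construction time and the factor $2^{(\log s)^C}$ are both at most $2^{\nu^{1/2+o(1)}}$. Each of the exponents $(\log s)^{1/2-\varepsilon}$ and $(\log n)^{1-\varepsilon}$ is $O(t^{1-\varepsilon}\log\nu)$. Either algorithm would therefore decide $\varphi$ in time
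$$2^{\nu^{1/2+o(1)}+O(\nu\,t^{-\varepsilon}\log\nu)}=2^{O(\nu^{1-\delta})}$$
for a constant $\delta>0$, contradicting Weak ETH. ∎
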